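\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf 1}

\title{Uniform-in-time propagation of chaos at the optimal rate\\
for the Boltzmann equation with soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
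\noindent We prove that the empirical measure of Kac's particle system stays
within $O(N^{-1/2})$ of the solution of the space-homogeneous Boltzmann equation,
in mean square in a negative Sobolev norm and uniformly in time. This holds for
every soft power-law potential $\gamma\in(-3,0)$, for data with finite Fisher
information and enough moments, and the rate is optimal. For $\gamma\le-1$ no rate
was known, even on bounded time intervals. The proof combines a decay estimate for
the linearized equation with a time-reversal bound on collisions between close
particles.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Two particles with velocities $v,w\in\R^3$ and relative velocity $u=v-w$ leave an
elastic collision with velocities
\[
v'=\tfrac12(v+w+|u|\sigma),\qquad w'=\tfrac12(v+w-|u|\sigma),\qquad
\sigma\in\mathbb S^2 .
\]
Let $\theta$ be the angle between $u$ and $\sigma$, and let
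$D\vp=\vp(v')+\vp(w')-\vp(v)-\vp(w)$. In weak form, the space-homogeneous
Boltzmann equation is
\begin{equation}\label{eq:B}
\frac{d}{dt}\jap{f_t,\vp}=\frac12\jap{f_t\otimes f_t,A\vp},\qquad
A\vp(v,w)=\int_{\mathbb S^2}B\,D\vp\,d\sigma,\qquad \vp\in C^2_b(\R^3),
\end{equation}
where the azimuthal angle is always integrated first. We consider kernels
\begin{equation}\label{eq:kernel}
B=|u|^\gamma b(\cos\theta),\qquad
c\,\theta^{-2-2s}\le b(\cos\theta)\le C\,\theta^{-2-2s}\quad\text{on }(0,\pi].
\end{equation}
A repulsive force decaying like the power $-q$ of the distance gives
$s=1/(q-1)$ and $\gamma=1-4s$. The potential is \emph{soft} if $q\in(2,5)$, that
is $\gamma\in(-3,0)$, and \emph{very soft} if $\gamma\le-2$.

In Kac's particle system, the velocities $V_1,\dots,V_N$ are initially independent
with law $f_0$, and each pair collides at rate $B\,d\sigma/(N-1)$. Since this rate
is infinite, the system is built by regularization. We call \emph{cut-off kernels}
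a sequence $B^n=\Phi^n(|u|)b^n(\cos\theta)$ such that
\[
\sup_u\int B^nd\sigma<\infty,\qquad B^n\ge c\jap{u}^\gamma,\qquad
0\le\Phi^n\le|u|^\gamma,\qquad 0\le b^n\le b,
\]
with $\Phi^n\to|u|^\gamma$ locally uniformly on $\{u\neq0\}$ and $b^n\to b$ a.e.
A \emph{Kac process} is any limit in law, in the Skorokhod space and at fixed $N$,
of the systems with kernels $B^n$. The processes built by Fournier and Mischler
\cite{FM} and by Tabary \cite{T} are of this kind. (Approximating $f_0$ in $L^1$
at the same time does not change the limit points.) These works prove that the
empirical measure $\mu^N_t=\frac1N\sum_i\delta_{V_i(t)}$ converges to $f_t$, for
$\gamma\in(-2,0)$ and $\gamma\in(-3,-2]$ respectively. They use compactness on
bounded time intervals and give no rate.

\subsection{Main results}

\subsubsection{The optimal rate for soft power laws}

Set
\[
k_\gamma=\max(3/2,\,-1-\gamma)\in[3/2,2).
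\]
Write $m_\ell(g)=\int\jap v^\ell g$ for the moments and
$I(g)=\int|\nabla g|^2/g$ for the Fisher information.

\begin{theorem}\label{thm:power}
Let $B$ be the kernel of a power law with $q\in(2,5)$, and let $k>k_\gamma$, for
instance $k=2$. There is $\bar\ell=\bar\ell(q,k)$ with the following property.
Let $f_0$ be a probability density with $I(f_0)+m_{\bar\ell}(f_0)<\infty$, and
let $f$ be the solution of \eqref{eq:B} considered in \cite{FM,T}. Then there is
$C$ such that, for every $N\ge2$ and every Kac process,
\begin{equation}\label{eq:main}
\sup_{t\ge0}\ \E\,\|\mu^N_t-f_t\|_{H^{-k}}^2\le\frac CN,\qquad
\E\sup_{t\le t_0}\|\mu^N_t-f_t\|_{H^{-k}}^2\le\frac{C(1+t_0)}N\quad(t_0\ge0).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:W}
Let $\alpha_1<1/(2k_\gamma)$ and $\alpha_2<1/(1+k_\gamma)$. If $\bar\ell$ is
large enough, the Wasserstein distances satisfy
\[
\sup_{t\ge0}\E\,W_1(\mu^N_t,f_t)\le CN^{-\alpha_1},\qquad
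\sup_{t\ge0}\E\,W_2^2(\mu^N_t,f_t)\le CN^{-\alpha_2}.
\]
\end{corollary}

\begin{remark}
The rate in \eqref{eq:main} is optimal: at $t=0$ the expectation equals
$(\|\delta_0\|^2_{H^{-k}}-\|f_0\|^2_{H^{-k}})/N$. For $\gamma\ge-5/2$ the range
of $k$ is optimal too, because $\mu^N_t\notin H^{-3/2}$. So is the threshold
$1/3$ for $\alpha_1$, because a measure with $N$ atoms is at distance at least
$cN^{-1/3}$ from a density bounded in $L^3$.
\end{remark}

\subsubsection{The general result}

The Fisher information only serves to produce a good solution of \eqref{eq:B}.
Let
\[
\mathbb D(g)=\iiint B\big(\sqrt{g(v')g(w')}-\sqrt{g(v)g(w)}\big)^2
d\sigma\,dv\,dw .
\]

\begin{theorem}\label{thm:general}
Assume \eqref{eq:kernel} with $\gamma\in(-3,0)$, $s\in(1/4,1)$ and
$\gamma+2s>-1$, and let $k>k_\gamma$. There is $\bar\ell=\bar\ell(\gamma,s,k)$
with the following property. Let $(f_t)_{t\ge0}$ be a weakly continuous family of
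probability densities solving \eqref{eq:B}, with
\begin{equation}\label{eq:reg}
\sup_{t\ge0}\|f_t\|_{L^3}<\infty,\qquad
m_{\bar\ell}(f_t)\text{ locally bounded on }[0,\infty),\qquad
\int_0^\infty\mathbb D(f_t)\,dt<\infty .
\end{equation}
Then \eqref{eq:main} holds for the cut-off systems with $n\ge n(N)$, and for
every Kac process.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:general} implies Theorem~\ref{thm:power}. Soft power laws have
$s\in(1/4,1)$ and $\gamma+2s=1-2s>-1$. The Fisher information of $f_t$ is
bounded, by \cite[Theorem 1.1]{FM} and \cite[Sections 4.6--4.7]{T}, and it
controls the $L^3$ norm. The bound on $\int\mathbb D$ passes from the particle
system to its limit by superadditivity and lower semicontinuity
\cite[Sections 3.2 and 4.2]{T}. Moments grow at most linearly by
\cite[Theorem 1]{CCLu}, see also \cite[Section 4.6.3]{T}. For very soft
potentials the Fisher bound rests on the numerical verification in \cite{ISV}.
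Theorem~\ref{thm:general} does not.
\end{remark}

\begin{remark}
The results have some limits. Our $\bar\ell$ is much larger than the one needed in
\cite{T} for convergence without a rate, and $C$ is not explicit. The general
theorem of \cite{T} includes non-physical kernels with $-2<\gamma+2s\le-1$, which
we do not reach. For $\gamma<-5/2$, we do not know whether \eqref{eq:main} holds
when $3/2<k\le k_\gamma$.
\end{remark}

\subsection{Related literature and proof strategy}

\textbf{Rates in Kac's program.} Mischler and Mouhot \cite{MM} obtained
uniform-in-time rates for Maxwell molecules and hard spheres. Optimal or nearly
optimal rates for these models are due to Norris \cite{No}, Cortez and Fontbona
\cite{CF} and Heydecker \cite{Hey}. For soft potentials, the only rate we know of
is that of Liu, Xu and Zhang \cite{LXZ}. They treat $\gamma\in(-1,0)$ on bounded
time intervals, and bound $\E W_2^2$ by $N^{-1/3}+N^{-\alpha}$, with $\alpha>0$
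depending on $\gamma$ and on the number of moments. Corollary~\ref{cor:W} allows
$\alpha_2>1/3$ for all $\gamma\in(-3,0)$ and all times.

For the Landau--Coulomb equation, Feng and Wang \cite{FW} recently bounded the
normalized relative entropy by $CN^{-1}e^{Ct\sqrt{\log N}}$, and by
$Ce^{-c(\log N)^{1/5}}$ uniformly in time. They work with a stronger notion of
distance than ours, and assume Gaussian decay and pointwise bounds on the
derivatives of $\log f_0$.

\textbf{Strategy of proof.} As in \cite{No,Hey}, we view $\mu^N-f$ as a solution
of the linearized equation, driven by a noise and a quadratic remainder. The
remainder is singular: $A\vp$ has size $|u|^{\gamma+2}$ near the diagonal. We
control it by a bootstrap at a scale $1/\Lambda$, where $\Lambda$ is a power of
$N$. Above this scale, a trilinear estimate in negative Sobolev spaces shows that
the remainder is absorbed by the smoothing of the linearized flow. The estimate is
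proved with Bobylev's identity, in the spirit of \cite{AMUXY,He}.

Far below this scale, the bootstrap says too little. There we use that the
particle system is reversible, and that its law is essentially bounded by $e^{CN}$
times the equilibrium law. This is a pathwise form of Villani's control of the
singularity by entropy production \cite{V}. It draws on the time reversal of Lyons
and Zheng \cite{LZ} and on the superexponential estimates of \cite{KOV}. The method
of mixtures \cite{PKL} makes the bound uniform over test functions. The noise is
then subtracted as in Da Prato and Debussche \cite{DD}.

\textbf{Large times.} The dual linearized flow decays modulo collision invariants.
We prove this with a barrier at large velocities and the Maxwellian spectral gap
at bounded ones, a splitting reminiscent of \cite{GMM}. The bootstrap therefore
lasts until times of order $N^3$. By then the particle system has reached
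equilibrium, thanks to the spectral gap of Carlen, Carvalho and Loss \cite{CCLo}.

\subsection{Notation and layout}

We work under the hypotheses of Theorem~\ref{thm:general}, and may assume
$k\le2$. After a translation and a rescaling, $f_0$ has the same momentum and
energy as the standard Gaussian $M$. We denote by $\Pi$ the orthogonal projection
of $L^2(M)$ onto the collision invariants, spanned by $1,v,|v|^2$. Fix
\[
\kappa=\tfrac13\min(1,\,2s-\tfrac12,\,\gamma+2s+1),\qquad
0<\eps\le\tfrac1{100}\min(\kappa,\,k-k_\gamma,\,1-s),\qquad
\beta=2s+\eps\neq1,
\]
and $a=\frac32+4\eps$, $m=22+120/\eps$, $m'=m+6$. With $\jap v^2=1+|v|^2$, we set
\[
\|g\|_{r,j}=\|\jap v^jg\|_{H^r},\qquad
\|h\|_-=\|h\|_{-3/2-\eps,\,m'},\qquad
\|\vp\|_+=\|\vp\|_{3/2+2s+2\eps,\,-m}.
\]
The order $\bar\ell$ is large in terms of these parameters. Constants, including
those in $\lesssim$, never depend on $N$, $n$ or time. We write $B_R$ for the ball
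$B(0,R)$.

Let $\chi$ be smooth and radial with values in $[0,1]$, equal to $1$ on $B_1$ and
supported in $B_2$. Let $P_\lambda$ be the Fourier multiplier
$\chi(\xi/\lambda)$. We put $\Delta_1=P_1$, and
$\Delta_\lambda=P_\lambda-P_{\lambda/2}$ for dyadic $\lambda\ge2$. We freely use
the Bernstein and Littlewood--Paley inequalities with polynomial weights, such as
$\|\Delta_\lambda g\|_{r,j}\approx\lambda^r\|\Delta_\lambda g\|_{0,j}$.

A \emph{background} is a probability density $g$ with
$\|g\|_{L^3}+m_{\bar\ell}(g)\lesssim1$. By interpolation, backgrounds are bounded
in the weighted $L^r$ spaces, $r<3$, that occur below.

Section~\ref{sec:ineq} contains the estimates on the collision operator.
Section~\ref{sec:lin} treats the linearized equation, and
Section~\ref{sec:chaos} the particle system.

\section{Functional inequalities for the collision operator}\label{sec:ineq}

A radial function $\Phi$ is \emph{admissible} if
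$|\partial^\alpha\Phi(u)|\le C_\alpha|u|^{\gamma-|\alpha|}$ for all $\alpha$. For
such a function, by default $\Phi=|u|^\gamma$, let
\[
L\vp(v,w)=\Phi(u)\int b\,(\vp(v')-\vp(v))\,d\sigma,\qquad
A\vp(v,w)=L\vp(v,w)+L\vp(w,v).
\]
We write $A_g\vp(v)=\int A\vp(v,w)g(w)\,dw$ and
\[
\cL(g,h,\vp)=\iint g(w)h(v)L\vp(v,w),\qquad
\cA(g,h,\vp)=\jap{h,A_g\vp}=\cL(g,h,\vp)+\cL(h,g,\vp).
\]
With $\vp^*(v,w)=\sup_{|x-v|\le|u|}|\nabla^2\vp(x)|$, Taylor's formula gives the
classical bounds
\begin{equation}\label{eq:taylor}
|D\vp|\lesssim\theta|u|^2\vp^*,\qquad |A\vp|\lesssim|\Phi(u)|\,|u|^2\vp^* .
\end{equation}

\subsection{Trilinear estimates}

\begin{prop}\label{prop:tri}
For admissible $\Phi$,
\begin{align}
|\cA(g,h,\vp)|&\lesssim\|g\|_{-1/2-\kappa,m'}\,\|h\|_-\,\|\vp\|_+,\label{eq:T}\\
|\cL(g,h,\vp)|&\lesssim\|g\|_{-1/2,m'}\,\|h\|_{0,m'}\,\|\vp\|_{2s+\eps,-m}.
\label{eq:T'}
\end{align}
\end{prop}

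\begin{proof}
We first take $\Phi$ supported in $B_R$, $R\ge1$, and prove both bounds without
weights, with constants $O(R^5)$. This factor is omitted in Steps 1 and 2.

\textit{Step 1: dyadic bounds.} Cutting $\Phi$ into dyadic shells gives
$|\partial^\alpha\hat\Phi(\zeta)|\lesssim\jap\zeta^{-\gamma-3-|\alpha|}$ for
$|\alpha|\le2$. Let $\xi^-=(\xi-|\xi|\sigma)/2$. Exchanging the directions of $u$
and $\xi$ in the spherical integral gives Bobylev's identity
\begin{equation}\label{eq:bob}
L(e^{i\xi\cdot})(v,w)=e^{i\xi\cdot v}\,\Phi(u)\int
b\big(\tfrac{\xi}{|\xi|}\cdot\sigma\big)\big(e^{-iu\cdot\xi^-}-1\big)d\sigma .
\end{equation}
Hence $\cL(g,h,\vp)=c\iint\mathfrak m(\xi,\zeta)\hat g(-\zeta)\hat h(\zeta-\xi)
\hat\vp(\xi)\,d\zeta\,d\xi$, where
\[
\mathfrak m(\xi,\zeta)=\int b\big(\tfrac{\xi}{|\xi|}\cdot\sigma\big)
\big[\hat\Phi(\zeta-\xi^-)-\hat\Phi(\zeta)\big]d\sigma .
\]
The multiplier of $\cA$ is $\mathfrak m(\xi,\zeta)+\mathfrak m(\xi,\xi-\zeta)$.
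Let $g$ and $\vp$ be dyadic pieces with frequencies $\lambda$ and $X$, and let
$g,h,\vp$ have unit $L^2$ norm.

Suppose $\lambda\le32X$. On the angles where $|\xi^-|\le\lambda/4$, Taylor's
formula and the azimuthal average give the pointwise bound
$(X/\lambda)^{2s}\lambda^{-\gamma-3}$. The other angles have
$b\,d\sigma$-measure $O((X/\lambda)^{2s})$, and we apply Minkowski's inequality
to them. Thus
\[
\|\mathfrak m(\xi,\cdot)\|_{L^2(\operatorname{supp}\hat g)}\lesssim
(X/\lambda)^{2s}\|\jap\cdot^{-\gamma-3}\|_{L^2(B_{2\lambda})}\lesssim
X^{2s}\lambda^{-1/2-2\kappa},
\]
because $\frac12+2\kappa<\min(2s,\gamma+2s+\frac32)$. Cauchy--Schwarz in $\zeta$
and then in $\xi$ gives
\begin{equation}\label{eq:dy1}
|\cL(g,h,\vp)|\lesssim X^{2s}\lambda^{-1/2-2\kappa}.
\end{equation}

Suppose $\lambda>32X$. Then
$\mathfrak m=-c_b\,\xi\cdot\nabla\hat\Phi(\zeta)+O(X^2\lambda^{-\gamma-5})$.
Since $\nabla\hat\Phi$ is odd, the multiplier of $\cA$ is
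$O(X^2\lambda^{-\gamma-5})$. Using $\|\hat\vp\|_{L^1}\lesssim X^{3/2}$, we get
\begin{equation}\label{eq:dy2}
|\cL(g,h,\vp)|\lesssim X^{5/2}\lambda^{-\gamma-4},\qquad
|\cA(g,h,\vp)|\lesssim X^{7/2}\lambda^{-\gamma-5}.
\end{equation}
The first bound is $\lesssim X^{2s}\lambda^{-\gamma-2s-3/2}$, so \eqref{eq:dy1}
holds in this case too.

\textit{Step 2: summation.} Summing \eqref{eq:dy1} over $\lambda$ and $X$ gives
\eqref{eq:T'}. For \eqref{eq:T}, we also cut $h$ into pieces of frequency
$\lambda'$. We must sum the dyadic bounds multiplied by
$\lambda^{1/2+\kappa}\lambda'^{\,3/2+\eps}X^{-3/2-2s-2\eps}$.

If $\lambda\le32X$, then $\lambda'\lesssim X$. Applying \eqref{eq:dy1} to both
halves of $\cA$, each of these $O(1+\log^2X)$ terms is $O(X^{-\eps})$. If
$\lambda>32X$, then $\lambda'\approx\lambda$, and \eqref{eq:dy2} bounds the term
by $X^{2-2s-2\eps}\lambda^{\kappa+\eps-\gamma-3}$. The sum over $\lambda$ is
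$O(X^{\kappa-\eps-(\gamma+2s+1)})$. Both contributions are summable in $X$.

\textit{Step 3: weights.} For general $\Phi$, cut $g$ and $h$ smoothly into pieces
supported where $\jap w\approx R_1$ and $\jap v\approx R_2$, with $R_1,R_2$
dyadic. Let $R=\max(R_1,R_2)$. For such pieces $|u|,|v'|,|w'|\lesssim R$, so we
may multiply $\Phi$ and $\vp$ by $\chi(\cdot/CR)$. The unweighted bounds then give
the weighted ones with a factor $R^{5+m}(R_1R_2)^{-m'}$, which is summable.
\end{proof}

By density, \eqref{eq:T} applies when $h$ is a measure with enough moments.

\begin{corollary}\label{cor:comm}
If $Q=P_\lambda$ or $Q=\Delta_\lambda$ with $\lambda\ge1$, then
\[
|\cA(g,h,Q\vp)-\cA(g,Qh,\vp)|\lesssim
\lambda^{-1/2-\kappa}\|g\|_{0,m'}\|h\|_-\|\vp\|_+ .
\]
\end{corollary}

\begin{proof}
Let $Q(y)$ be the kernel of $Q$, which is even. By translation invariance, the
difference is $\int Q(y)\,\cA(g-g(\cdot-y),h,\vp(\cdot-y))\,dy$. Use
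\eqref{eq:T} and
$\|g-g(\cdot-y)\|_{-1/2-\kappa,m'}\lesssim|y|^{1/2+\kappa}\jap y^{m'}\|g\|_{0,m'}$.
\end{proof}

\subsection{Two pointwise inequalities}

Sobolev's embedding gives $\|\vp\|_{C^\beta(B(x,1))}\lesssim\jap x^m\|\vp\|_+$.
Since $2s<\beta<2$, it follows that
\begin{equation}\label{eq:point}
|L\vp(v,w)|\lesssim(|u|^{\gamma+1}+|u|^{\gamma+\beta})\jap v^m\jap w^m\|\vp\|_+ .
\end{equation}
Both powers of $|u|$ lie in $L^r_{\rm loc}$ for some $r>3/2$, so they can be
integrated against a background.

\begin{lemma}\label{lem:min}
Let $\Phi\ge0$ be admissible and let $g$ be a background. If $\vp\ge0$ and
$\vp(v)=0$, then $A_g\vp(v)\ge-C\jap v^2\|\vp\|_+$.
\end{lemma}

\begin{proof}
Clearly $L\vp(v,w)\ge0$. In $L\vp(w,v)$, the angles with $|w'-w|\le1$ are
controlled by the $C^\beta(B(w,1))$ norm. The other angles exist only if $|u|>1$.
They have measure $O(|u|^{2s})$, and there $\vp(w')-\vp(w)\ge-\vp(w)$. So
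$L\vp(w,v)\ge-C(|u|^{\gamma+1}+|u|^{\gamma+\beta})\jap w^m\|\vp\|_+$, which we
integrate against $g$.
\end{proof}

Next comes a Povzner inequality, with $\Phi=|u|^\gamma$, for the weights
\[
\varpi_{p,r}(v)=\jap v^p\big(1+r^4\jap v^{-4}\big)^{-2},\qquad p\ge6,\quad r\ge0 .
\]

\begin{lemma}\label{lem:pov}
For $|w|\le|v|$, with constants independent of $r$,
\[
A\varpi_{p,r}(v,w)\le\Big[-c\jap v^\gamma+C\jap v^{\gamma-1}\jap w^2
+C\jap v^{-2}|u|^{\gamma+2}\one_{|u|\le1}\Big]\varpi_{p,r}(v).
\]
\end{lemma}

\begin{proof}
Write $\varpi_{p,r}=\Psi(\jap v^2)$. The function
$\iota=x\Psi'/\Psi=p/2+4r^4/(x^2+r^4)$ satisfies $p-2\iota\le x\iota'\le0$ and
$\iota\ge3$. So $x^2\Psi''/\Psi=\iota^2-\iota+x\iota'$ lies between two positive
constants. Moreover $\Psi/x^2$ increases and $\Psi(2x)\lesssim\Psi(x)$.

Let $x=\jap v^2$, $y=\jap w^2$ and $z=(x-y)\sin^2(\theta/2)$. With $\phi$ the
azimuthal angle,
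\[
\jap{v'}^2=x-z+|v\times w|\sin\theta\cos\phi,\qquad
\jap{w'}^2=y+z-|v\times w|\sin\theta\cos\phi .
\]
As $|v\times w|\le|u||w|$, the average of $D\varpi_{p,r}$ over $\phi$ is at most
\[
\big[\Psi(x-z)+\Psi(y+z)-\Psi(x)-\Psi(y)\big]+C\theta^2|u|^2|w|^2x^{-2}\Psi(x).
\]
By convexity the bracket is non-positive. It is at most $-c\Psi(x)$ when
$y\le x/4$ and $\theta\in[\frac\pi3,\frac{2\pi}3]$. If $y\le x/4$, then
$|u|\approx\jap v$ and the claim follows. Otherwise
$\jap v^{\gamma-1}\jap w^2\gtrsim\jap v^{\gamma+1}$, which dominates both
$\jap v^\gamma$ and $\jap v^{-2}|u|^{\gamma+2}\one_{|u|>1}$.
\end{proof}

\section{Smoothing and decay for the linearized equation}\label{sec:lin}

\subsection{Uniform bounds on the solution}

By H\"older's inequality and the energy bound,
\[
\int_{|u|\le1}|u|^{\gamma+2}f_t(w)\,dw\lesssim\|f_t\|_{L^{3/2}(B(v,1))}
\le\|f_t\|_{L^1(B(v,1))}^{1/2}\|f_t\|_{L^3}^{1/2}\lesssim\jap v^{-1}.
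\]
Since $\gamma>-3$, Lemma~\ref{lem:pov} gives $c_1>0$ such that, for
$p\in\{6,\bar\ell\}$,
\begin{equation}\label{eq:povf}
\int_{|w|\le|v|}A\varpi_{p,r}(v,w)f_t(w)\,dw\le
\big(-2c_1\jap v^\gamma+C\one_{|v|\le C}\big)\varpi_{p,r}(v).
\end{equation}
For $T_0\ge1$, let $r(t)=(T_0+c_1|\gamma|t/8)^{1/|\gamma|}$. Then
$r(t)^{-8}\lesssim(1+t)^{-8/3}$ and
\begin{equation}\label{eq:dtw}
|\partial_t\varpi_{p,r(t)}|=\frac{c_1r^{4+\gamma}}{r^4+\jap v^4}\,\varpi_{p,r(t)}
\le c_1\jap v^\gamma\varpi_{p,r(t)} .
\end{equation}

\begin{lemma}\label{lem:f}
The densities $f_t$ are backgrounds, uniformly in $t\ge0$, and
$\|f_t-M\|_{-1/2,m'}\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:reg}, the weights and the collision invariants are allowed as test
functions in \eqref{eq:B}. Take $T_0=1$. By the symmetry of $A$, \eqref{eq:povf}
and \eqref{eq:dtw},
\[
\frac d{dt'}\jap{f_{t'},\varpi_{\bar\ell,r(t-t')}}\lesssim r(t-t')^{-8}.
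\]
Integrating over $[0,t]$ gives $m_{\bar\ell}(f_t)\lesssim m_{\bar\ell}(f_0)+1$.

Let $t_j\to\infty$. Since $\int\mathbb D<\infty$, there are $t_j'$ with
$t_j'-t_j\to0$ and $\mathbb D(f_{t_j'})\to0$. Any weak limit of $f_{t'_j}$ is a
density with the momentum and energy of $M$. It has $\mathbb D=0$ by lower
semicontinuity \cite[Section 3.2]{T}, so it equals $M$. By \eqref{eq:B} and
\eqref{eq:taylor}, $f_{t_j}$ has the same limit. Finally, bounded sets for
$\|\cdot\|_{0,m'+1}$ are precompact for $\|\cdot\|_{-1/2,m'}$.
\end{proof}

\subsection{Smoothing for the dual equation}

Let $\mathsf e(t)=1+t^{-\vartheta}$, where $\vartheta=(2s-2\eps)/(2s-\eps)<1$.

\begin{lemma}\label{lem:smooth}
Let $\Phi\ge\jap u^{-5}$ be admissible, let $g_t$ be backgrounds, and let
$\nu\in[0,1]$. Suppose that on $[0,t_1]$ the function
$\partial_t\vp-A_{g_t}\vp-\nu\Delta\vp$ is a polynomial in $v$, and that
$|\vp_t|\le y(t)\jap v^{14}$, with $y>0$ Lipschitz and $y'\ge-y$. If
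$\cN=\sup_{t\le t_1}\|\vp_t\|_+/(\mathsf e(t)y(t))$ is finite, then for every
$\eta>0$
\[
\cN\le C\,\frac{\|\vp_0\|_{a,-m}}{y(0)}+\eta
+C_\eta\sup_{t\le t_1}\frac{\|\vp_t\|_{L^2(M)}}{y(t)},
\]
with constants independent of $t_1$, $y$ and $\nu$.
\end{lemma}

\begin{proof}
Let $W=\jap v^{-m}$. For large dyadic $\lambda$, put $\psi=\Delta_\lambda\vp$,
$z=z_\lambda=\|W\psi\|_{L^2}$ and $H=W^2\psi$. We claim that
\begin{equation}\label{eq:ode}
z'\le-c\lambda^{2s-\eps}z+C\lambda^{-2}\|\vp\|_+
\qquad\text{whenever }z\ge\lambda^{-10}y .
\end{equation}
At such times, split according to whether $\jap v^6\le\lambda^{\eps/2}$, and use
$|\psi|\lesssim y\jap v^{14}$ on the complement. By the choice of $m$,
\begin{equation}\label{eq:trade}
\|\jap v^6W\psi\|_{L^2}\lesssim\lambda^{\eps/2}z,\qquad\text{hence}\qquad
\|H\|_{r,m'}\lesssim\lambda^{r+\eps/2}z\quad\text{for each }r .
\end{equation}

\textit{Step 1: reduction to a smooth background.} The polynomial is annihilated
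by $\Delta_\lambda$, and $\jap{\Delta\psi,H}\le Cz^2$. By
Corollary~\ref{cor:comm} and \eqref{eq:trade},
\[
zz'\le\cA(g,H,\psi)+C\lambda^{-2}z\|\vp\|_++Cz^2 .
\]
Let $\tilde g$ be the convolution of $g$ with a compactly supported mollifier at
scale $\lambda^{-6\eps}$. Then
$\|g-\tilde g\|_{-1/2,m'}\lesssim\lambda^{-3\eps}$, and
$|\nabla^j\tilde g|\lesssim\lambda^{30\eps}\jap w^{-2m}$ for $j\le2$. By
\eqref{eq:T'}, both $\cL(H,g,\psi)$ and $\cL(g-\tilde g,H,\psi)$ are
$O(\lambda^{2s-3\eps/2}z^2)$. The remaining part of $\cA(g,H,\psi)$ is
\[
\cL(\tilde g,H,\psi)=\tfrac12\cL(\tilde g,W^2,\psi^2)-\tfrac12\mathcal D,\qquad
\mathcal D=\iiint\Phi\,b\,\tilde g(w)W(v)^2(\psi(v')-\psi(v))^2 .
\]

\textit{Step 2: the first term.} Let $F(v,w)=W(v)^2\tilde g(w)$. The
pre/post-collisional change of variables gives
\[
\cL(\tilde g,W^2,\psi^2)=\iiint\Phi\,b\,\psi(v)^2\big(F(v',w')-F(v,w)\big).
\]
On the collision sphere, the derivatives of $F$ of order at most two are
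$O(\lambda^{30\eps}(1+|v|^2+|w|^2)^{-m})$, by conservation of energy. By Taylor's
formula on the sphere, the integral of $b\,(F(v',w')-F(v,w))$ over $\sigma$ is
at most $C(|u|+|u|^2)$ times this bound. Integrating in $w$, we get
\[
|\cL(\tilde g,W^2,\psi^2)|\lesssim\lambda^{30\eps}\|\jap v^{5/2}W\psi\|_{L^2}^2
\lesssim\lambda^{31\eps}z^2 .
\]

\textit{Step 3: coercivity.} Let $\bar g$ be the restriction of $\tilde g$ to a
fixed ball carrying at least half of its mass. It is bounded in $L^3$. The
coercivity estimate of \cite{ADVW} states that, for such $\bar g$ and all $G$,
\[
\iiint_{\theta\le\pi/2}b\,\bar g(w)(G(v')-G(v))^2\ge
c\|G\|_{H^s}^2-C\|G\|_{L^2}^2 .
\]
Apply it to $G=W_1\psi$, where $W_1=\jap v^{-5/2}W$. On the domain of integration,
$\Phi W^2\gtrsim W_1^2$ and $|W_1(v')-W_1(v)|\lesssim\theta W_1(v')$. The regular
change of variables $v\mapsto v'$ of \cite{ADVW}, whose Jacobian is at least
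$1/8$, gives
$\iiint_{\theta\le\pi/2}b\,\theta^2\bar g(w)G(v')^2\lesssim\|G\|_{L^2}^2$.
Therefore $\mathcal D\ge(c\lambda^{2s}-C)\|W_1\psi\|_{L^2}^2$. Also
\[
z^2\le\|W_1\psi\|_{L^2}\|\jap v^{5/2}W\psi\|_{L^2}
\lesssim\|W_1\psi\|_{L^2}\,\lambda^{\eps/2}z .
\]
So $\mathcal D\ge c\lambda^{2s-\eps}z^2$. For large $\lambda$ this absorbs all the
other multiples of $z^2$, which proves \eqref{eq:ode}.

\textit{Step 4: summation.} Since $y'\ge-y$, we may apply \eqref{eq:ode} to
$(z-\lambda^{-10}y)_+$. Duhamel's formula and the bound $y(t')\le e^{t-t'}y(t)$
for $t'\le t$ give
\[
\frac{z_\lambda(t)}{y(t)}\lesssim
e^{-c\lambda^{2s-\eps}t}\lambda^{-a}\frac{\|\vp_0\|_{a,-m}}{y(0)}
+\lambda^{-2-2s+\eps}\mathsf e(t)\cN+\lambda^{-10}.
\]
Now $\|\vp\|_+\lesssim\sum_\lambda\lambda^{3/2+2s+2\eps}z_\lambda$ and
$\sum_\lambda\lambda^{2s-2\eps}e^{-c\lambda^{2s-\eps}t}\lesssim t^{-\vartheta}$.
Splitting the sum at a large $\lambda_1$, we obtain
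\[
\cN\lesssim\frac{\|\vp_0\|_{a,-m}}{y(0)}+\lambda_1^{-1/4}(\cN+1)
+\lambda_1^4\sup_t\frac{\|W\vp_t\|_{L^2}}{y(t)} .
\]
We choose $\lambda_1$ large, and then use
$\|W\vp\|_{L^2}\le\eta'y+C_{\eta'}\|\vp\|_{L^2(M)}$ with $\eta'$ small.
\end{proof}

\subsection{Decay modulo collision invariants}

\begin{prop}\label{prop:dual}
Let $t_*>0$ and $g_t=f_{t_*-t}$. For every $\vp_0\in C_c^\infty$ with
$\|\vp_0\|_{H^a}\le1$, the equation $\partial_t\vp=A_{g_t}\vp$ has a solution on
$[0,t_*]$ such that, uniformly in $t_*$,
\[
\|\vp_t\|_+\lesssim\mathsf e(t),\qquad
\|\vp_t-\Pi\vp_t\|_+\lesssim\mathsf e(t)(1+t)^{-8/3}.
\]
\end{prop}

\begin{proof}
\textit{Step 1: existence.} For $\nu\in(0,1]$, mollify $g$ at scale $\nu$, take
$\Phi=|u|^\gamma\jap{\nu u}^{-2}$, and add $\nu\Delta\vp$ to the equation. Then
$A_g$ maps $C_b^\beta$ to $C_b$, and
$\nabla A_g\vp=A_g\nabla\vp+A_{\nabla g}\vp$. As $\beta<2$, Duhamel's formula for
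the heat equation gives a solution with bounded $v$-derivatives of all orders.

Let $y(t)=1+\sup_{t'\le t}\|\jap v^{-2}\vp_{t'}\|_{L^\infty}$.
Lemma~\ref{lem:smooth} gives $\|\vp_t\|_+\lesssim\mathsf e(t)y(t)$. At a point
where the supremum is attained, apply Lemma~\ref{lem:min} to
$(y-1)\jap v^2\mp\vp_t$. Since $A\jap\cdot^2=0$, we find
$y'\lesssim y+\|\vp\|_+\lesssim\mathsf e\,y$ almost everywhere. Thus, uniformly
in $\nu$,
\begin{equation}\label{eq:finite}
|\vp_t|\lesssim e^{Ct}\jap v^2,\qquad\|\vp_t\|_+\lesssim e^{Ct}\mathsf e(t).
\end{equation}
The equation gives equicontinuity in time. So along a sequence $\nu\to0$ the
solutions converge in $C^\beta_{\rm loc}$, locally uniformly on $(0,t_*]$. By
\eqref{eq:point}, the limit solves the equation pointwise and is $C^1$ in $t>0$.
It satisfies \eqref{eq:finite}.

Put $h=\vp-\Pi\vp$. Then $\partial_th=A_gh-\Pi A_gh$, and
$|\Pi A_gh|\lesssim\jap v^2\|h\|_+$ by \eqref{eq:T}. Let $T_0$ be large, and set
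$\varpi_t=\varpi_{6,r(t)}$ and $d(t)=r(t)^{-8}$. Then
\[
\tfrac14d\jap v^6\le\varpi_t\le d\jap v^{14},\qquad |d'|\le Cd/T_0 .
\]
In the rest of the proof, only the constants $C_*$ depend on $T_0$. Consider the
following finite, non-decreasing functions of $t_1$:
\[
\Gamma=\sup_{t\le t_1}\Big\|\frac{h_t}{\varpi_t}\Big\|_{L^\infty},\qquad
\cN=\sup_{t\le t_1}\frac{\|h_t\|_+}{\mathsf e(t)d(t)},\qquad
\cE=\sup_{t\le t_1}\frac{\|h_t\|_{L^2(M)}}{d(t)} .
\]

\textit{Step 2: the barrier.} We show that $\Gamma\le C_*+C\cN$. By
\eqref{eq:finite}, the supremum $\Gamma$ is attained at some $(t,v)$, and
$\Gamma\le C_*$ if $t\le1$. Suppose $t>1$ and, say, $h_t(v)=\Gamma\varpi_t(v)$.
Then $\partial_th\ge\Gamma\partial_t\varpi$ at this point. By \eqref{eq:povf}, and
by Lemma~\ref{lem:pov} with $v,w$ exchanged when $|w|>|v|$,
\[
A_g\varpi_t\le-2c_1\jap v^\gamma\varpi_t+Cd .
\]
Lemma~\ref{lem:min} applied to $\Gamma\varpi_t-h_t$, together with
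\eqref{eq:dtw}, now gives
\[
-c_1\Gamma\jap v^\gamma\varpi_t\le\partial_th\le
-2c_1\Gamma\jap v^\gamma\varpi_t+C\jap v^2(\Gamma+\cN)d .
\]
Hence $\Gamma\jap v\lesssim\Gamma+\cN$. If $|v|$ exceeds a fixed constant, this
gives $\Gamma\lesssim\cN$. Otherwise
$\Gamma d\lesssim h_t(v)\lesssim\|h_t\|_+\lesssim\cN d$.

Lemma~\ref{lem:smooth} with $y=\Gamma d$ gives $\cN\le C_*+\eta\Gamma+C_\eta\cE$.
Taking $\eta$ small, we conclude that
\begin{equation}\label{eq:GN}
\Gamma+\cN\le C(C_*+\cE).
\end{equation}

\textit{Step 3: the spectral gap.} We have
\[
\frac12\frac d{dt}\|h\|_{L^2(M)}^2=-\frac14\iiint B\,M(v)M(w)(Dh)^2
+\cA(g-M,Mh,h).
\]
The gap for Maxwell molecules (see \cite{BM}) states that
$\iiint M(v)M(w)(Dh)^2\ge c\|h\|^2_{L^2(M)}$ when $\Pi h=0$. Moreover
$B\ge cR_0^\gamma$ on $\{|v|^2+|w|^2\le R_0^2\}$, and the complement contributes
$O(e^{-R_0^2/4}\Gamma^2d^2)$ to the last triple integral. By \eqref{eq:T} and
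\eqref{eq:GN}, the function $x=\|h\|^2_{L^2(M)}/d^2$ satisfies, for $t\ge1$,
\[
x'\le-\big(cR_0^\gamma-C/T_0\big)x
+C\big(e^{-R_0^2/4}+\|g_t-M\|_{-1/2,m'}\big)(C_*+\cE(t))^2 .
\]
Choose $R_0$ large and then $T_0$ large. By Lemma~\ref{lem:f}, there are $c_2>0$
and $T_1$, independent of $t_*$, such that
\[
x'\le-c_2x+\big(c_2/4+C\one_{t\ge t_*-T_1}\big)(C_*+\cE(t))^2 .
\]
It follows that
$\cE(t)^2\le C_*+C\int_0^t\one_{t'\ge t_*-T_1}\cE(t')^2dt'$. Gronwall's lemma
bounds $\cE$ uniformly in $t_*$, and \eqref{eq:GN} then bounds $\cN$. Finally,
$\partial_t\Pi\vp=\Pi A_gh$ is integrable in time, so $\Pi\vp$ stays bounded.
\end{proof}

\begin{corollary}\label{cor:lin}
Let $\omega_t$ be absolutely continuous for $\|\cdot\|_{0,m'}$, with $\omega_0=0$
and
\[
\jap{\partial_t\omega,\vp}=\cA(f_t,\omega,\vp)+\jap{S_t,\vp},\qquad
|\jap{S_t,\vp}|\le\mathsf s(t)\|\vp\|_+ .
\]
If $S_t$ vanishes on the collision invariants for $t>1$, then
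\[
\|\omega_t\|_{H^{-a}}\lesssim\sup_{t'\le\min(1,t)}\mathsf s(t')
+\sup_{t'\le t}\frac{\mathsf s(t')}{1+t-t'} .
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:dual} with $t_*=t$. Then
$\jap{\omega_t,\vp_0}=\int_0^t\jap{S_{t'},\vp_{t-t'}}\,dt'$. For $t'>1$ we may
replace $\vp$ by $\vp-\Pi\vp$, and $\mathsf e(t)(1+t)^{-5/3}$ is integrable.
\end{proof}

\section{Propagating chaos}\label{sec:chaos}

Probability measures are bounded in $H^{-k}$, so we may assume that $N$ is large.
We work with the cut-off system, with $n$ large in terms of $N$, and write $A^n$
for the operator in \eqref{eq:B} with kernel $B^n$. Let $\mu=\mu^N$, $\rho=\mu-f$
and $\mu^{(2)}=\frac1{N(N-1)}\sum_{i\ne j}\delta_{(V_i,V_j)}$. The process
\[
\mathcal M_t(\vp)=\jap{\mu_t-\mu_0,\vp}
-\frac12\int_0^t\jap{\mu^{(2)}_{t'},A^n\vp}\,dt'
\]
is a martingale with jumps $D\vp/N$.

\subsection{The bootstrap hypothesis}

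Set
\[
\Lambda=N^{1/(2k)},\qquad P=P_\Lambda,\qquad R=\Lambda^{\eps/(2m'+4)},\qquad
K=\Lambda^{2-k+5\eps},\qquad T=8N^3 .
\]
Note that $\Lambda^{-k}=N^{-1/2}$. We stop the system at
\[
\tau=T\wedge\inf\big\{t\ge0:\ \|P\rho_t\|_{H^{-a}}\ge\Lambda^{\eps-k}
\ \text{ or }\ \max_i|V_i(t)|\ge R\big\}.
\]
Let $\bar\mu(x)=\Lambda^3\mu(B(x,1/\Lambda))$ be the local density of particles.

\begin{lemma}\label{lem:boot}
For $t<\tau$,
\begin{equation}\label{eq:boot}
\|\bar\mu\|_{0,2m'+4}\lesssim1,\quad\|\bar\mu\|_{L^3}\lesssim K,\quad
\|\rho\|_-\lesssim\Lambda^{\eps-3/2},\quad
\|(1-P)\rho\|_{H^{-k}}\lesssim\Lambda^{-k}.
\end{equation}
Moreover, if $\psi$ has spectrum in $B_{2\lambda}$, with
$1\le\lambda\le4\Lambda$, and $j\in\{1,2\}$, then
\begin{equation}\label{eq:pairs}
\iint\jap{\Lambda u}^{-2m'-12}(\psi^*)^j\,\mu(dv)\mu(dw)\lesssim
\Lambda^{\eps-3}K^2\lambda^{7j/2-1}\|\psi\|_{0,-m'}^j .
\end{equation}
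\end{lemma}

\begin{proof}
Bernstein's inequality gives
$\|P\rho\|_{L^2}\lesssim\Lambda^{3/2+5\eps-k}\le\Lambda^{-\eps}$ and
$\|P\rho\|_{L^3}\lesssim K$. Since $\mu$ is supported in $B_R$, the function
$P\mu$ is rapidly decreasing and negligible outside $B_{2R}$. So $P\mu$ satisfies
the first two bounds. Let $\eta\ge0$ be a Schwartz function, positive on
$\overline{B_1}$, with spectrum in $B_1$. Then
$\bar\mu\lesssim\Lambda^3\eta(\Lambda\cdot)*\mu=\Lambda^3\eta(\Lambda\cdot)*P\mu$,
so $\bar\mu$ satisfies them too.

For $\lambda\ge\Lambda/2$,
\[
\|\Delta_\lambda\mu\|_{L^2}^2\lesssim\lambda^3\iint\jap{\Lambda u}^{-4}
\mu(dv)\mu(dw)\lesssim(\lambda/\Lambda)^3\|\bar\mu\|_{L^2}^2 .
\]
Hence $\|(1-P)\rho\|_{H^{-r}}\lesssim\Lambda^{-r}$ for each $r>3/2$, and
$\|\rho\|_{H^{-3/2-\eps}}\lesssim\Lambda^{-3/2}$. To insert the weight, write
$\rho=\chi(\cdot/R)\rho-(1-\chi(\cdot/R))f$. The first term costs a factor
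$R^{m'}\le\Lambda^\eps$. The second is $O(\Lambda^{-2})$ for
$\|\cdot\|_{0,m'}$, as $\bar\ell$ is large.

For \eqref{eq:pairs}, let $\mathsf k_\lambda=\lambda^3\jap{\lambda\cdot}^{-4}$ and
$G=\mathsf k_\lambda*(\jap\cdot^{-m'}|\psi|)$. From $\psi=P_{2\lambda}\psi$ we get
$\psi^*\lesssim R^{m'}\lambda^2\jap{\Lambda u}^{m'+4}G(v)$ for $v\in B_R$. Both
$G$ and $\mathsf k_\Lambda$ vary by bounded factors on balls of radius
$1/\Lambda$. So the left side of \eqref{eq:pairs} is at most a constant times
\[
\Lambda^{\eps-3}\lambda^{2j}\int G^j(\mathsf k_\Lambda*\bar\mu)\,\bar\mu\,dx
\lesssim\Lambda^{\eps-3}\lambda^{2j}K^2\|G\|_{L^{3j}}^j .
\]
Young's inequality gives
$\|G\|_{L^{3j}}\lesssim\lambda^{3/2-1/j}\|\psi\|_{0,-m'}$.
\end{proof}

\subsection{Time reversal and collisions between close particles}

Let $\Omega_0$ be the event where $\sum_i|V_i(0)|^2\le C_0N$ and
$\sum_i\log f_0(V_i(0))\le C_0N$. For large $C_0$ we have
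$\PP(\Omega_0^c)\lesssim N^{-20}$. This follows from Rosenthal's inequality for
the first sum, and from $\E\prod_if_0(V_i(0))=\|f_0\|_{L^2}^{2N}$ for the second.
With $\pi=M^{\otimes N}$,
\begin{equation}\label{eq:dom}
\one_{\Omega_0}f_0^{\otimes N}\le e^{C_1N}\pi .
\end{equation}
For $\delta>0$, a bounded time interval $I$ and $\vp\in C^2$, all deterministic,
define
\[
X^\delta_I(\vp)=\frac12\int_I\jap{\mu_t^{(2)},\one_{|u|<\delta}A^n\vp}\,dt,\qquad
E^\delta_I(\vp)=\int_I\Big\langle\mu^{(2)}_t,
\one_{|u|<\delta}\int B^n(D\vp)^2d\sigma\Big\rangle dt .
\]
By \eqref{eq:taylor}, the integrand of $E$ is $O(|u|^{\gamma+4}(\vp^*)^2)$, which
is not singular. The next lemma controls $X$ by $E$.

\begin{lemma}\label{lem:rev}
$\E\big[\one_{\Omega_0}\exp\big(NX^\delta_I(\vp)-NE_I^\delta(\vp)\big)\big]
\le e^{C_1N}$.
\end{lemma}

\begin{proof}
By \eqref{eq:dom}, it suffices to prove the bound $1$ for the process started from
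$\pi$, which is stationary and reversible. Attach to each collision the number
$\jmath$ obtained by truncating $-\one_{|u|<\delta}D\vp$ to $[-1,1]$. Let $\Sigma$
be the sum of $\jmath$ over the collisions that occur in $I$, and let
\[
U=\frac N2\int_I\Big\langle\mu_t^{(2)},\int B^n(1-e^{\jmath})\,d\sigma
\Big\rangle dt .
\]
The exponential martingale of a jump process with bounded rates gives
$\E_\pi e^{\Sigma+U}=1$. Reversing time in $I$ preserves the law, preserves $U$,
and changes the sign of $\Sigma$. So
$\E_\pi e^U\le\E_\pi[e^U\cosh\Sigma]=1$. For $|u|<\delta$ we have
$1-e^\jmath\ge-\jmath-\jmath^2\ge D\vp-2(D\vp)^2$. Hence
$U\ge N(X_I^\delta-E_I^\delta)$.
\end{proof}

We will apply this to the dyadic subintervals of $[0,T]$. Those of generation $l$
have length $2^{-l}T$. Up to a null set, every subinterval of $[0,T]$ is a
disjoint union of dyadic ones, with at most two from each generation.

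\begin{lemma}\label{lem:vel}
$\PP(\max_i|V_i(\tau)|\ge R)\lesssim1/N$.
\end{lemma}

\begin{proof}
Define $p$ by $R^p=N^6$; it does not depend on $N$. Let $\vp=\jap v^p$,
$\delta=1/\Lambda$, and
\[
S=\sup_{t\le\tau}m_p(\mu_t),\qquad J=\int_0^\tau m_{p+\gamma}(\mu_t)\,dt .
\]
If $\tau>0$, then $S\lesssim N^6$ and $J\lesssim N^9$. The event of the lemma
implies $S\ge N^5$, so it suffices to prove $\E S\lesssim T$.

\textit{Step 1: the drift.} For $t<\tau$, the first bound in \eqref{eq:boot} gives
$m_2(\mu)\lesssim1$ and
$\int_{\delta\le|u|\le1}|u|^{\gamma+2}\mu(dw)\lesssim\jap v^{-2}$. We use
Lemma~\ref{lem:pov} with $r=0$. After enlarging $C$, the first two terms of its
bracket have a non-negative sum when $|u|<\delta$. So for large $n$
\[
\tfrac12\jap{\mu^{(2)},\one_{|u|\ge\delta}A^n\vp}\le
-2c\,m_{p+\gamma}+Cm_{p+\gamma-1}\le-c\,m_{p+\gamma}+C .
\]

For $I\subset[0,\tau]$, the bound $m_{p-2}\lesssim R\,m_{p+\gamma}$ gives
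\[
E_I^\delta(\vp)\lesssim\Lambda^{-1}\int_Im_{p-2}^2\,dt\lesssim
\Lambda^{-1/2}\min(SJ,\,N^{12}|I|).
\]
Apply Lemma~\ref{lem:rev} and Markov's inequality to $\pm2^i\vp$, for all
$i\in\mathbb Z$ and all dyadic $I$, allowing a failure probability
$e^{-N-2l-|i|}$ in generation $l$. On an event $\Omega_1$ with
$\PP(\Omega_1^c)\lesssim N^{-20}$, we then have
\[
|X_I^\delta(\vp)|\le2^iE_I^\delta(\vp)+C2^{-i}(1+l+|i|)\qquad\text{for all }i,I .
\]
Choose $2^{-i}\approx(E^\delta_I(\vp)+2^{-l})^{1/2}$ and sum over generations:
\[
\sup_{t\le\tau}|X^\delta_{[0,t]}(\vp)|\lesssim
(\log N)^2\big(1+\Lambda^{-1/4}\sqrt{SJ}\big).
\]
Thus, on $\Omega_1$ and for $t\le\tau$,
\begin{equation}\label{eq:mom}
m_p(\mu_t)+c\int_0^tm_{p+\gamma}\le
m_p(\mu_0)+CT+o(1)(S+J)+\mathcal M_t(\vp),
\end{equation}
where $o(1)$ is deterministic and tends to $0$ as $N\to\infty$.

\textit{Step 2: the martingale.} By \eqref{eq:taylor} and
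$\max_i\jap{V_i}^p\le Nm_p$, the bracket of $\mathcal M(\vp)$ at time $\tau$ is
$\lesssim N^{-1}\int_0^\tau m_{2p+\gamma}\le SJ$. By the crude bounds on $S$ and
$J$ and Cauchy--Schwarz, $\Omega_1^c$ contributes $O(1)$ to the expectations
below. Taking the expectation of \eqref{eq:mom} at $t=\tau$ gives
\[
\E J\le CT+o(1)\,\E(S+J).
\]
Taking the supremum in $t$ and using the Burkholder--Davis--Gundy inequality gives
\[
\E S\le CT+o(1)\,\E(S+J)+C\sqrt{\E S\ \E J}.
\]
Together these imply $\E S\lesssim T$.
\end{proof}

\subsection{The noise}

From now on $\lambda\le4\Lambda$ is dyadic, and
\[
\vp_\lambda=\Delta_\lambda P\vp,\qquad \delta_\lambda=1/(\lambda\Lambda).
\]
Thus $P\vp=\sum_\lambda\vp_\lambda$. We collect the initial fluctuation, the
martingale and the close collisions in the function $Y_\lambda(t)$ defined by
\begin{equation}\label{eq:Y}
\jap{Y_\lambda(t),\vp}=\jap{\rho_0,\vp_\lambda}+\mathcal M_t(\vp_\lambda)
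+X^{\delta_\lambda}_{[0,t]}(\vp_\lambda)\qquad(t\ge0),
\end{equation}
and by $Y_\lambda(t)=0$ for $t<0$. For integers $i\ge0$, let
\[
Z_i=\sum_\lambda\lambda^{-3/2-\eps}\sup\big\{\|Y_\lambda(t)-Y_\lambda(t')\|_{0,m'}:\
t\in[i,i+1],\ t\le\tau,\ 0\le t-t'\le\lambda^{-2s}\big\},
\]
with $\sup\emptyset=0$.

\begin{prop}\label{prop:noise}
Let $p=16/\eps$. There is an event $\Omega_2$ with $\PP(\Omega_2^c)\lesssim1/N$
such that $\E[\one_{\Omega_2}Z_i^p]\lesssim N^{-p/2}$ for all $i$.
\end{prop}

\begin{proof}
We treat the three terms of \eqref{eq:Y} separately. Let $Q_\lambda$ be the kernel
of $\Delta_\lambda P$. For a given collision, consider the function
$\Theta(x)=D[Q_\lambda(\cdot-x)]$. Taylor's formula gives
\begin{equation}\label{eq:jump}
\|\Theta\|_{0,m'}\lesssim\lambda^{3/2}\min(1,\lambda|u|\theta)\min(1,\lambda|u|)
(\jap v+\jap w)^{m'} .
\end{equation}

\textit{Step 1: the initial term and the martingale.} We use the
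Burkholder--Rosenthal inequality in Hilbert space \cite{Pi}. It bounds the $p$-th
moment of the supremum of a martingale by the $(p/2)$-th moment of its bracket
plus the $p$-th moment of its largest jump. For the initial sum of independent
terms, it gives
$\E\|\Delta_\lambda P\rho_0\|_{0,m'}^p\lesssim(\lambda^3/N)^{p/2}$.

Up to time $\tau$, the martingale part of $Y_\lambda$ has jumps $\Theta/N$, of
norm $O(\lambda^{3/2}N^{-1/2})$. By \eqref{eq:jump}, its bracket grows at a rate
at most
\[
\frac{C\lambda^{3+2s}}N\iint(|u|+\lambda^{-1})^{\gamma+2s}(\jap v+\jap w)^{2m'}
\mu(dv)\mu(dw)\lesssim\frac{\lambda^{3+2s}}N .
\]
Here we used $\lambda\lesssim\Lambda$, $-1<\gamma+2s<2$, and the first bound in
\eqref{eq:boot}. Cover $[i-1,i+1]$ by $O(\lambda^{2s})$ intervals of length
$\lambda^{-2s}$. The supremum in $Z_i$ then has $L^p(\PP)$ norm
$O(\lambda^{2s/p+3/2}N^{-1/2})$. This is summable against $\lambda^{-3/2-\eps}$.

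\textit{Step 2: the close collisions.} Fix $\lambda$ and a dyadic interval $I$ of
generation $l$. For $x\in L^2(\R^3)$, let
\[
\mathsf X(x)=X_I^{\delta_\lambda}\big((\jap\cdot^{m'}x)_\lambda\big),\qquad
\mathsf E(x)=E_I^{\delta_\lambda}\big((\jap\cdot^{m'}x)_\lambda\big).
\]
The norm of the linear form $\mathsf X$ is the $\|\cdot\|_{0,m'}$ norm of the
increment over $I$ of the last term of \eqref{eq:Y}. Put
$\varsigma^2=\Lambda^{\eps-3}K^2\delta_\lambda^{\gamma+4}\lambda^6$. If
$I\subset[0,\tau]$, the quadratic form $\mathsf E$ satisfies
\begin{equation}\label{eq:trace}
\mathsf E(x)\lesssim\varsigma^2|I|\,\|x\|^2,\qquad
\operatorname{Tr}\mathsf E\lesssim\lambda\,\varsigma^2|I| .
\end{equation}
The first bound follows from \eqref{eq:taylor} and \eqref{eq:pairs} with $j=2$.
For the second, taking the trace replaces $(D\vp)^2$ by $\|\Theta\|^2_{0,m'}$. We
then use \eqref{eq:jump} and
$\mu\otimes\mu(|u|<1/\Lambda)\lesssim\Lambda^{-3}$.

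Let $\mathcal H\subset L^2$ be a finite-dimensional subspace, and let $\xi$ be an
independent standard Gaussian vector in $\mathcal H$. Set
$F=N(\mathsf X-\mathsf E)$ and $\alpha^2=1/(N\varsigma^2|I|)$. By
Lemma~\ref{lem:rev}, Fubini's theorem and Markov's inequality,
\[
\log\E_\xi e^{F(\alpha\xi)}\le(C_1+1)N+2l
\]
on $\Omega_0$, outside an event of probability $e^{-N-2l}$. On the other hand,
shift $\xi$ by $x/\alpha$ and apply Jensen's inequality. For all
$x\in\mathcal H$ simultaneously,
\[
\log\E_\xi e^{F(\alpha\xi)}\ge F(x)-N\alpha^2\operatorname{Tr}\mathsf E
-\frac{\|x\|^2}{2\alpha^2}.
\]
Take $\|x\|^2=1/(\varsigma^2|I|)$. If $I\subset[0,\tau]$, then \eqref{eq:trace}
and $\lambda\le N$ give $\mathsf X(x)\lesssim1+l/N$. In other words,
\[
\|\mathsf X|_{\mathcal H}\|\le C\varsigma|I|^{1/2}(1+l/N).
\]
The event where this inequality fails increases with $\mathcal H$. So the same
probability bound holds for $\mathcal H=L^2$.

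Let $\Omega_2\subset\Omega_0$ be the event where the inequality holds for all
$\lambda$ and all dyadic $I\subset[0,\tau]$. A union bound gives
$\PP(\Omega_2^c)\lesssim1/N$. On $\Omega_2$, we sum over generations. The
increment over any subinterval of $[0,\tau]$ of length at most $\lambda^{-2s}$ is
then $O(\varsigma\lambda^{-s})$. Finally,
\[
\lambda^{-3/2-s}\varsigma
=\Lambda^{\eps/2}K\,\lambda^{-(\gamma+2s+1)/2}\Lambda^{-(\gamma+7)/2}
\le\Lambda^{-k+6\eps-(\gamma+3)/2}\le N^{-1/2}.\qedhere
\]
\end{proof}

\subsection{The remainder}

Define $\mathcal R_t$ by
\begin{equation}\label{eq:Prho}
\jap{P\rho_t,\vp}=\sum_\lambda\jap{Y_\lambda(t),\vp}
+\int_0^t\big[\cA(f_{t'},P\rho_{t'},\vp)+\mathcal R_{t'}(\vp)\big]dt' .
\end{equation}

\begin{prop}\label{prop:rem}
For $t<\tau$ and $n$ large, $|\mathcal R_t(\vp)|\lesssim N^{-1/2}\|\vp\|_+$.
\end{prop}

\begin{proof}
Split $|u|^\gamma=\Phi^\flat+\Phi^\sharp$, with
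$\Phi^\flat=P_{8\Lambda}|\cdot|^\gamma$. By scaling, both parts are admissible
uniformly in $\Lambda$. Moreover $|\Phi^\flat|\lesssim\Lambda^{-\gamma}$, and
$|\Phi^\sharp|\lesssim|u|^\gamma\jap{\Lambda u}^{-j}$ for every $j$. Let
\[
\Phi^{(\lambda)}=|u|^\gamma\one_{|u|\ge\delta_\lambda}-\Phi^\flat
=\Phi^\sharp\one_{|u|\ge\delta_\lambda}-\Phi^\flat\one_{|u|<\delta_\lambda}.
\]
We mark $A$ and $\cA$ with the superscript of their kernel. Since $A^\flat\vp$
vanishes on the diagonal, expanding $\mu=f+\rho$ gives
\begin{align*}
\mathcal R(\vp)={}&\big[\cA(f,\rho,P\vp)-\cA(f,P\rho,\vp)\big]
-\tfrac12\cA^\sharp(f,f+2\rho,P\vp)\\
&+\tfrac12\cA^\flat(\rho,\rho,P\vp)+\tfrac1{2(N-1)}\cA^\flat(\mu,\mu,P\vp)\\
&+\tfrac12\sum_\lambda\jap{\mu^{(2)},A^{(\lambda)}\vp_\lambda}
+\tfrac12\sum_\lambda\jap{\mu^{(2)},\one_{|u|\ge\delta_\lambda}(A^n-A)\vp_\lambda}.
\end{align*}
Take $\|\vp\|_+=1$. We show that each term is $O(\Lambda^{-k})$, recalling that
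$k\le2$.

\textit{First line.} The bracket is $O(\Lambda^{-2-\kappa+\eps})$ by
Corollary~\ref{cor:comm} and \eqref{eq:boot}. By \eqref{eq:bob}, the function
$A^\sharp P\vp$ has no frequencies below $4\Lambda$ in either $v$ or $w$. So we
may apply $1-P$ to the first two arguments of $\cA^\sharp$. Then \eqref{eq:T}
gives the same bound.

\textit{Second line.} By \eqref{eq:bob}, $A^\flat P\vp$ has no frequencies above
$20\Lambda$ in either variable. So we may apply $P_{20\Lambda}$ to the first two
arguments of $\cA^\flat$. By \eqref{eq:T} and \eqref{eq:boot},
\[
|\cA^\flat(\rho,\rho,P\vp)|\lesssim\Lambda^{1-\kappa+\eps}\|\rho\|_-^2
\lesssim\Lambda^{-2-\kappa+3\eps},\qquad
|\cA^\flat(\mu,\mu,P\vp)|\lesssim\|\bar\mu\|_{0,m'}^2\lesssim1 .
\]

\textit{Third line.} We have
\[
|u|^2|\Phi^{(\lambda)}|\lesssim(\delta_\lambda^{\gamma+2}+\Lambda^{-\gamma-2})
\jap{\Lambda u}^{-2m'-12},\qquad
\|\vp_\lambda\|_{0,-m'}\lesssim\lambda^{-3/2-2s-2\eps}.
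\]
By \eqref{eq:taylor} and \eqref{eq:pairs} with $j=1$, the first sum is at most a
constant times
\begin{align*}
\Lambda^{\eps-\gamma-5}K^2\sum_\lambda\lambda^{-2\eps}
\big(\lambda^{-(\gamma+2s+1)}+\lambda^{1-2s}\big)
&\lesssim\Lambda^\eps K^2(\Lambda^{-\gamma-5}+\Lambda^{-3})\\
&=\Lambda^{-k+11\eps}\big(\Lambda^{-(k+\gamma+1)}+\Lambda^{1-k}\big).
\end{align*}
This is $O(\Lambda^{-k})$ because $k\ge k_\gamma+100\eps$. The second sum only
involves $v,w\in B_R$ with $|u|\ge\delta_\lambda$. By Taylor's formula, it tends
to $0$ as $n\to\infty$ at fixed $N$, uniformly in $\vp$ and in the configuration.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\textit{Step 1: times before $T$.} Let $\bar Y_\lambda(t)$ be the average of
$Y_\lambda$ over $[t-\lambda^{-2s},t]$. Put
\[
\zeta=\sum_\lambda(Y_\lambda-\bar Y_\lambda),\qquad\omega=P\rho-\zeta .
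\]
By \eqref{eq:Prho}, $\omega$ is absolutely continuous and $\omega_0=0$. It solves
the equation of Corollary~\ref{cor:lin} with
\[
\jap{S_t,\vp}=\mathcal R_t(\vp)+\cA(f_t,\zeta_t,\vp)
+\sum_\lambda\lambda^{2s}\jap{Y_\lambda(t)-Y_\lambda(t-\lambda^{-2s}),\vp}.
\]
For $t\in[i,i+1]$ with $t\le\tau$, we have $\|\zeta_t\|_-\lesssim Z_i$. If also
$t<\tau$, then \eqref{eq:T} and Proposition~\ref{prop:rem} give
$|\jap{S_t,\vp}|\lesssim(N^{-1/2}+Z_i)\|\vp\|_+$.

If $\vp$ is a collision invariant, then $\vp_1=\vp$ and the other $\vp_\lambda$
vanish. So $\jap{\omega_t,\vp}$ is constant for $t\ge1$, and $\jap{S_t,\vp}=0$ for
$t>1$. Corollary~\ref{cor:lin} therefore gives, for $t\le\tau$,
\begin{equation}\label{eq:path}
\|P\rho_t\|_{H^{-a}}\lesssim N^{-1/2}+Z_0+\max_{i\le t}\frac{Z_i}{1+t-i}.
\end{equation}
By Proposition~\ref{prop:noise},
\[
\PP\big(\|P\rho_\tau\|_{H^{-a}}\ge\Lambda^{\eps-k}\big)\lesssim
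N^{-1}+T\Lambda^{-16}\lesssim N^{-1}.
\]
Together with Lemma~\ref{lem:vel} and right-continuity, this shows that
$\PP(\tau<T)\lesssim1/N$. For $t<\tau$, \eqref{eq:boot} and $a\le k$ allow us to
replace the left side of \eqref{eq:path} by $\|\rho_t\|_{H^{-k}}$. This norm is
bounded on the exceptional events. Hence, for $t<T$,
\begin{equation}\label{eq:short}
\E\|\rho_t\|^2_{H^{-k}}\lesssim\frac1N
+\sum_{i\le t}\frac{\E[\one_{\Omega_2}Z_i^2]}{(1+t-i)^2}\lesssim\frac1N .
\end{equation}
Using $\max_{i\le t_0}Z_i^2\le\sum_{i\le t_0}Z_i^2$, we likewise get the second
estimate in \eqref{eq:main} for $t_0<T$. It is trivial for $t_0\ge T$.

\textit{Step 2: times after $N^3$.} The dynamics preserves the spheres of given
total momentum and energy. For the kernel $B\equiv1$ and our normalization of the
rates, the generator has a spectral gap on each sphere that is bounded below
independently of $N$ \cite{CCLo}. On the spheres that meet $\Omega_0$, we have
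$B^n\ge cN^{-3/2}$. Comparing Dirichlet forms, the gap there is at least
$cN^{-3/2}$.

By \eqref{eq:dom}, for $t\ge N^3$ the law of the system is therefore within
$2\PP(\Omega_0^c)+e^{C_1N-cN^{3/2}}$, in total variation, of the average of
$f_0^{\otimes N}$ over these spheres. This average is the law of
\[
\Big(\bar V+\frac{\mathsf d_V}{\mathsf d_G}(G_i-\bar G)\Big)_{i\le N}.
\]
Here the $G_i$ are independent standard Gaussians, independent of $V(0)$, and
$\bar V,\mathsf d_V,\bar G,\mathsf d_G$ are the empirical means and standard
deviations of $V(0)$ and $G$. Outside an event of probability $O(1/N)$, the ratio
$\mathsf d_V/\mathsf d_G$ lies in $[1/2,2]$ and $\mathsf d_G\ge1$. There, the
$H^{-k}$ distance from the empirical measure of this vector to $M$ is at most a
constant times
\[
\Big\|\frac1N\sum_i\delta_{G_i}-M\Big\|_{H^{-k}}+|\bar V|+|\bar G|
+|\mathsf d_V-\mathsf d_G| .
\]
Each term has second moment $O(1/N)$. Thus
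\begin{equation}\label{eq:long}
\E\|\mu_t-M\|_{H^{-k}}^2\lesssim1/N\qquad\text{for }t\ge N^3 .
\end{equation}
Given $t\ge N^3$, both \eqref{eq:short} and \eqref{eq:long} apply to a system of
$N'=\lfloor t^{1/3}\rfloor\ge N$ particles. They give the deterministic bound
$\|f_t-M\|^2_{H^{-k}}\lesssim1/N'\le1/N$. With \eqref{eq:long}, this extends
\eqref{eq:short} to all times.

\textit{Step 3: removing the cut-off.} The map $v\mapsto\delta_v\in H^{-k}$ is
bounded and continuous. So both estimates pass to the limit $n\to\infty$ at the
times where the limit process almost surely does not jump. These times are dense,
and right-continuity gives the others.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:W}]
Take $k$ close to $k_\gamma$, and $R_1=N^\eta$ with $\eta$ small. The expected
energy of $\mu_t$ equals the energy of $f_t$. Testing $\rho_t$ against
$|v|^2\chi(v/R_1)$, we get for large $\bar\ell$
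\[
\E\int|v|^2(1-\chi(v/R_1))\,d(\mu_t+f_t)\lesssim R_1^4N^{-1/2}.
\]
Let $\mathsf j_h$ be a mollifier at scale $h\le1$. If $\vp(0)=0$ and
$|\nabla\vp|\le\jap v$, then
$\|\mathsf j_h*(\chi(\cdot/R_1)\vp)\|_{H^k}\lesssim R_1^4h^{1-k}$. Taking the
supremum over such $\vp$,
\[
\E\sup_\vp\jap{\mathsf j_h*\rho_t,\vp}\lesssim R_1^4h^{1-k}N^{-1/2}.
\]
By Kantorovich duality, this supremum is the transport cost between
$\mathsf j_h*\mu_t$ and $\mathsf j_h*f_t$ for the length metric $\jap v|dv|$. That
metric dominates both $|v-w|$ and $c|v-w|^2$. Therefore
\[
\E W_j^j(\mu_t,f_t)\lesssim h^j+R_1^4h^{1-k}N^{-1/2},\qquad j=1,2 .
\]
Choose $h=N^{-1/(2k)}$ for $j=1$, and $h=N^{-1/(2k+2)}$ for $j=2$.
\end{proof}

\end{document}
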